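\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\title{Finitely generated suspensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A suspension is a finitely generated group with a homomorphism to $\Z$ whose kernel, the fibre, is free. Dahmani and Touikan made three conjectures on the suspensions of unipotent polynomially growing automorphisms of $F_n$, and studied the case of linear growth. We settle all three.

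We solve the mixed Whitehead problem and prove the Minkowski property for every suspension. There is no assumption of unipotence or growth, and the fibre may have infinite rank. The monofibration conjecture is false, already for linear growth. For quadratic growth, one group can have infinitely many non-conjugate unipotent monodromies.

As an application, conjugacy is decidable for automorphisms of free groups of arbitrary rank whose suspensions are finitely generated. It remains decidable when the action of the conjugator on finitely many conjugacy classes of tuples is prescribed.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Conjugacy of automorphisms, and mapping tori}

Let $\alpha$ be an automorphism of a free group $F$. Its mapping torus $G=F\rtimes_\alpha\bk t$, in which $tft^{-1}=\alpha(f)$, has a homomorphism $\chi:G\to\Z$ that kills $F$ and sends $t$ to $1$. The pair $(G,\chi)$ carries the same information as the conjugacy class of $[\alpha]$ in $\Out(F)$. Indeed, let $(G',\chi')$ be built from $\beta\in\Aut(F')$. An isomorphism $F\to F'$ conjugates $[\alpha]$ to $[\beta]$ exactly when it extends to an isomorphism $\theta:G\to G'$ with $\chi'\theta=\chi$. It conjugates $\alpha$ to $\beta$ exactly when one can take $\theta(t)=t'$.

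Mapping tori were used in this way by Sela \cite{Sel} and Dahmani \cite{Dah} for irreducible and for atoroidal automorphisms. Dahmani and Touikan \cite{DT21} reduced the conjugacy problem in $\Out(F_n)$ to questions on mapping tori of polynomially growing automorphisms. In \cite{DT} they answered these questions for unipotent linear growth, and deduced that conjugacy is decidable among automorphisms whose polynomial part is unipotent linear. Bartlett \cite{Bar} treated polynomial parts of finite order. The problem has also been solved for linear growth \cite{CoL,KLV}, for unipotent polynomial growth \cite{FH19}, and in rank three \cite{DFMT}.

These questions reach beyond $\Out(F_n)$, because $G$ can be finitely generated when $F$ is not. This happens for closed surface groups, and for many subgroups of $F_n\rtimes\Z$. We call \emph{suspension} a finitely generated group $G$ with a homomorphism $\chi:G\to\Z$ whose kernel $F$, the \emph{fibre}, is free. We allow $\chi=0$, so that the class is closed under taking finitely generated subgroups. An algorithm receives a suspension as a finite presentation together with the values of $\chi$ on the generators.

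\begin{thm}\label{thm:conj}
Let $\alpha\in\Aut(F)$ and $\beta\in\Aut(F')$ be automorphisms of free groups of arbitrary rank, with finitely generated mapping tori. Let $P_1,\dots,P_k$ and $P'_1,\dots,P'_k$ be finite tuples in $F$ and $F'$. One can decide whether some isomorphism $F\to F'$ conjugates $[\alpha]$ to $[\beta]$ and sends every $P_i$ to a conjugate of $P'_i$. The same holds with $\alpha,\beta$ in place of $[\alpha],[\beta]$.
\end{thm}

The case of finite rank and $k=0$ is the conjugacy problem in $\Out(F_n)$ and $\Aut(F_n)$, and already contains \cite[Theorems 1.1 and 1.6]{DT}. Taking $P_i=P_i'$ solves the conjugacy problem in every McCool group, that is, in the stabiliser in $\Out(F_n)$ of finitely many conjugacy classes of tuples.

\subsection{Growth of automorphisms}

A suspension has \emph{finite rank} if $\chi\neq0$ and $F$ is finitely generated. Its \emph{monodromy} $\alpha$ is the conjugation on $F$ by an element $t$ such that $\chi(t)$ is the positive generator of $\chi(G)$. The suspension is \emph{polynomial of degree $d$} if the cyclically reduced length of $\alpha^n(g)$ is $O(n^d)$ for every $g\in F$, and $d$ is minimal with this property. Degree $0$ means that $[\alpha]$ has finite order. By a theorem of Macura \cite{Mac}, isomorphic polynomial suspensions have the same degree, whatever their fibres. A polynomially growing automorphism is \emph{unipotent} if its action on the abelianisation of $F$ is.

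\subsection{Objectives and results}

Let $G=F_n\rtimes_\alpha\Z$, with $\alpha$ unipotent and polynomially growing. The three conjectures of \cite{DT} are the following.
\begin{enumerate}
\item \emph{Monofibration.} Any other unipotent polynomial monodromy of $G$ has rank $n$ and is conjugate to $[\alpha]^{\pm1}$.
\item \emph{Minkowski property.} There is a computable characteristic finite quotient $Q$ of $G$ for which $\Out(G)\to\Out(Q)$ has torsion-free kernel.
\item \emph{Mixed Whitehead problem} (in the sense of \cite{BV}). The orbit problem is solvable for the action of the fibre-preserving automorphisms of $G$ on tuples of conjugacy classes of tuples.
\end{enumerate}
The main results of \cite{DT}, Theorems 1.3--1.5 there, concern their linear case, with the Minkowski property extended to finitely generated subgroups. (We use the numbering of the arXiv version.) We prove the last two conjectures without any hypothesis on the automorphism or on the rank.

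\begin{thm}[Mixed Whitehead problem, see Section \ref{sec:general}]\label{thm:MWP}
There is an algorithm that takes two suspensions $(G,\chi)$, $(G',\chi')$ and finite tuples $P_1,\dots,P_k$ in $G$ and $P'_1,\dots,P'_k$ in $G'$, and does the following.
\begin{enumerate}[(1)]
\item It decides whether there are an isomorphism $\theta:G\to G'$ and elements $\gamma_i\in G'$ with $\theta(P_i)=\gamma_iP'_i\gamma_i^{-1}$ for all $i$.
\item It decides whether there is such a solution with $\chi'\theta=\chi$, and computes the set of vectors $(\chi'(\gamma_1),\dots,\chi'(\gamma_k))\in\Z^k$ given by these solutions.
\end{enumerate}
\end{thm}

The third conjecture follows from (2) with $G'=G$ and $\chi'=\pm\chi$, while (1) treats the full automorphism group.

\begin{thm}[Minkowski property, see Section \ref{sec:Mink}]\label{thm:Mink}
Given any suspension $G$, one can compute a characteristic finite quotient $Q$ of $G$ such that $\Out(G)\to\Out(Q)$ has torsion-free kernel.
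\end{thm}

It was known that $\Out(G)$ is residually finite \cite{DHKT} and of type VF, hence virtually torsion-free \cite{AGHW}. Theorem \ref{thm:Mink} provides a torsion-free \emph{congruence} subgroup, and computes it.

In the first conjecture, the equality of ranks follows from work of Cashen and Levitt \cite{CaL}. The statement about conjugacy fails.

\begin{thm}[Failure of monofibration, see Section \ref{sec:mono}]\label{thm:mono}\
\begin{enumerate}[(1)]
\item There are unipotent linearly growing $\alpha,\beta\in\Aut(F_5)$ with isomorphic mapping tori, such that $[\alpha]$ is conjugate to neither $[\beta]$ nor $[\beta]^{-1}$.
\item There are infinitely many conjugacy classes of unipotent quadratically growing elements of $\Out(F_3)$ whose mapping tori are all isomorphic.
\end{enumerate}
\end{thm}

Part (1) contradicts \cite[Theorem 1.3]{DT}. The proof of Lemma 3.12 there assumes that two unipotent fibrations orient the centres of the vertex groups either all alike or all oppositely, which is not so in our example. We use from \cite{DT} only the construction of canonical trees, which does not depend on that lemma.

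\begin{proof}[Proof of Theorem \ref{thm:conj}]
Apply Theorem \ref{thm:MWP}(2) to the mapping tori, and ask whether the zero vector occurs. This says that all $\gamma_i$ lie in $F'$. For automorphisms rather than outer classes, add the tuples $(t)$ and $(t')$.
\end{proof}

\subsection{Overview of the arguments and methods}

A polynomial suspension of positive degree has a canonical splitting with virtually abelian edge groups and vertex groups of smaller degree. The mixed Whitehead problem does not pass to these vertex groups, since two crossings of the same edge give conjugators that must agree modulo the edge group. We therefore allow conditions of this kind, and we compute the whole set of integer parameters attached to the solutions. This stronger problem does pass to the vertex groups. In degree zero it reduces to a theorem of Dahmani and Guirardel \cite{DG11}, applied to virtually free groups. The separation into orbit problems at the vertices and linear algebra on the edges comes from \cite[Section 5]{DT}. A computation close to our degree zero case appears in \cite[Lemma 8.1]{OR}.

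A general suspension is hyperbolic relative to polynomial ones. In infinite rank this rests on a theorem of Linton \cite{Lin}, which is used in the same way in \cite{AGHW}. We then follow the usual route through a JSJ splitting \cite{Sel,DG11,DT21}. We cannot invoke the reduction of \cite{DT21}, because it requires effective coherence, which we do not prove. We bound the isomorphisms between rigid vertex groups directly, by making the Bestvina--Paulin argument \cite{Pau} effective: the absence of a limiting $\R$-tree is certified by finitely many linear inequalities. Our algorithms use unbounded searches, and give no complexity estimate.

The proof of the Minkowski property uses no splitting. In infinite rank, the torsion of $\Out(G)$ is visible in the abelianisation of the fibre. In finite rank, it is enough to make the order of the monodromy in a finite quotient sufficiently divisible.

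\section{Background on equations and graphs of groups}

\subsection{Conventions}

Suspensions are torsion-free, finitely presented \cite{FH99} and residually finite \cite{Bau}. Hence they are Hopfian, and their word problem can be solved from any finite presentation.

A subset of a finitely generated abelian group is \emph{Presburger} if it is defined, in coordinates, by a first-order formula of $(\Z,+,<)$. To compute it means to produce such a formula; this is the meaning in Theorem \ref{thm:MWP}(2). Presburger sets are effectively closed under Boolean operations and affine maps, and their emptiness is decidable.

We often split a problem into finitely many cases. If the data on the two sides visibly do not match, for instance if an elliptic element has to be sent to a hyperbolic one, the case is discarded without comment.

\subsection{Frames and equations}\label{sec:frames}

Given groups $G$ and $G'$, we look for an isomorphism $\theta:G\to G'$ and elements $\gamma_1,\dots,\gamma_k\in G'$, called \emph{frames}, that satisfy finitely many \emph{equations}
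\begin{equation}\label{eq:eq}
\gamma_i^{-1}\theta(g)\gamma_j=g'\qquad(g\in G\text{ and }g'\in G'\text{ given}).
\end{equation}
We write $\theta_i(g)=\gamma_i^{-1}\theta(g)\gamma_i$. The equations are the edges of a graph on the set of frames, whose components we call \emph{blocks}. Using a spanning tree of a block, one expresses its frames in terms of one of them, as $\gamma_j=\theta(g_j)^{-1}\gamma_ig'_j$. The remaining equations of the block then take the form $\theta_i(h)=h'$. Thus a set of equations is an instance of the mixed Whitehead problem, with one tuple per block.

Replacing each $g$ by $g'$ in \eqref{eq:eq} gives equations from $G'$ to itself. Their solutions $(\phi,(\delta_i))$ form a group $M$. It acts transitively on the solutions of the original equations, by
\[
(\theta,(\gamma_i))\longmapsto(\phi\theta,(\phi(\gamma_i)\delta_i)).
\]

\begin{thm}[{Dahmani--Guirardel \cite[Theorem 8.1]{DG11}}]\label{thm:DG}
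If $G$ and $G'$ are hyperbolic, possibly with torsion, one can decide whether the equations have a solution, and compute a finite generating set of $M$.
\end{thm}

The reference gives generators for the image of $M$ in $\Aut(G')$. The kernel is a product of centralisers of tuples, which are computable in a hyperbolic group.

\subsection{Isomorphisms of graphs of groups}\label{sec:gog}

Let $\X$ be a finite graph of groups. An oriented edge $e$ has a terminal vertex $\tau(e)$ and a monomorphism $\tau_e:\X_e\to\X_{\tau(e)}$. In the Bass group, $\bar e=e^{-1}$ and $\tau_{\bar e}(x)\,e=e\,\tau_e(x)$. A \emph{path} is a product $g_0e_1g_1\cdots e_ng_n$, where $e_1\cdots e_n$ is an edge path and the $g_r$ lie in the vertex groups along it. The group $G=\pi_1(\X,v_0)$ consists of the closed paths at $v_0$. The vertices of its Bass--Serre tree $T$ are the cosets $p\X_v$, with $p$ a path from $v_0$ to $v$.

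An isomorphism $\X\to\X'$ consists of a graph isomorphism $\sigma$, isomorphisms $\theta_v$ and $\theta_e=\theta_{\bar e}$ of the vertex and edge groups, and elements $\eps_e\in\X'_{\tau(\sigma e)}$ with
\begin{equation}\label{eq:bass}
\eps_e^{-1}\,\theta_{\tau(e)}(\tau_e(x))\,\eps_e=\tau_{\sigma e}(\theta_e(x))\qquad(x\in\X_e).
\end{equation}
It induces an isomorphism $\Theta$ of Bass groups, which extends the $\theta_v$ and satisfies $\Theta(e)=\eps_{\bar e}\,\sigma(e)\,\eps_e^{-1}$. By \cite{Bas}, the pairs formed by an isomorphism $\theta:G\to G'$ and a $\theta$-equivariant isomorphism $\theta_*:T\to T'$ are exactly those given by
\begin{equation}\label{eq:theta}
\theta(g)=q\,\Theta(g)\,q^{-1},\qquad\theta_*(p\X_v)=q\,\Theta(p)\,\X'_{\sigma v},
\end{equation}
where $q$ is a path from $v'_0$ to $\sigma v_0$. By adjusting $q$ and the $\eps_e$, one can compose any $\theta_v$ or $\theta_e$ with an inner automorphism without changing $\theta$.

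For a frame $\gamma_i$, we also write $\theta_i$ for the map $\gamma_i^{-1}\theta_*:T\to T'$. An \emph{anchor} for this frame is a condition $\theta_i(x)=x'$, where $x=p_i\X_v$ and $x'=p'_i\X'_{v'}$ are given vertices. It holds if and only if $\sigma v=v'$ and
\begin{equation}\label{eq:anchor}
\gamma_i=q\,\Theta(p_i)\,\lambda_i\,{p'_i}^{-1}\quad\text{for some }\lambda_i\in\X'_{v'}.
\end{equation}

\begin{rem}\label{rem:affine}
Extend $\chi':G'\to\Z$ to the Bass group, sending the edges of a maximal subtree to $0$. Fix $\sigma$ and an anchor for each frame. By \eqref{eq:theta} and \eqref{eq:anchor}, the homomorphism $\chi'\theta$ and the integers $\chi'(\gamma_i)$ are explicit affine functions of the $\chi'\theta_v$, $\chi'(\eps_e)$, $\chi'(\lambda_i)$ and of $\chi'(q)$. The last of these ranges freely over $\chi'(G')$.
\end{rem}

\section{Polynomial suspensions}

\subsection{Canonical structural trees}

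The trees below are not new. In degree one they come from \cite{DT}. In higher degree they go back to Macura \cite{Mac}, and acylindrical or canonical versions are constructed in \cite{KV,Mut,AGHW}. We need them in the following effective form.

\begin{prop}\label{prop:tree}
Each polynomial suspension $G$ of degree $d\geq1$ acts minimally on a tree $T$, not a point, with the following properties.
\begin{enumerate}[(1)]
\item For the restriction of $\chi$, the vertex stabilisers are polynomial suspensions of degree less than $d$, and the edge stabilisers are polynomial suspensions whose fibre has rank at most $1$. The quotient graph of groups is computable.
\item Every isomorphism $\theta:G\to G'$ between such groups, whether or not it preserves the fibres, induces an equivariant isomorphism $\theta_*:T\to T'$. The resulting isomorphisms between two given edge stabilisers belong, up to inner automorphisms, to a computable finite list.
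\item To each elliptic $h\neq1$ is attached a computable vertex $c(h)$, such that $\theta_*(c(h))=c(\theta(h))$ for all $\theta$. In particular the centraliser of $h$ fixes $c(h)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite{FH18} we can compute $m\geq1$ such that $\alpha^m$ is unipotent, together with a completely split train track map $f:Y\to Y$ representing it. The degree can be read from $f$. Let $G_0=\bk{F,t^m}$.

\smallskip\noindent\emph{Degree one.} By \cite[Theorem 2.7 and Propositions 3.2--3.7]{DT}, the group $G_0$ acts on a unique minimal bipartite tree $T$ as follows, and $T$ is computable.
\begin{itemize}
\item A white vertex $w$ has stabiliser $F_w\times\bk{t_w}$, with $F_w\leq F$ non-abelian of finite rank.
\item A black vertex has stabiliser $\Z^2$. This group fixes the incident edges and is maximal abelian in the adjacent white groups.
\item The non-trivial powers of $t_w$ fix exactly the ball of radius $2$ about $w$.
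\end{itemize}
Moreover the action is $4$-acylindrical, two edges at $w$ have stabilisers meeting in $\bk{t_w}$, and $\bk{t_w,t_{w'}}\cong\Z^2$ when $w,w'$ are at distance $2$. By uniqueness the action extends to $G$. The action of $t$ is computed by conjugating the groups $F_w$, and (1) follows.

The stabiliser in $G$ of a white vertex has infinite centre and contains $F_2$. By acylindricity its image under $\theta$ fixes a vertex of $T'$, which must be white and unique. By symmetry, $\theta$ induces a bijection of white vertices. Two white vertices are at distance $2$ exactly when their stabilisers share a copy of $\Z^2$, so this bijection extends to the trees.

An edge stabiliser $G_e$ is a Klein bottle group, which has finite outer automorphism group, or is $\Z^2$. In the second case, let $w$ run over the finitely many neighbours of the black end of $e$. The cyclic groups $Z(G_w)\cap G_e$ must be sent to their counterparts in $G'$, and two of them are independent. This leaves a computable finite list and proves (2).

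For (3), let $c(h)$ be the centre of the bounded subtree fixed by $h^n$, for $n$ sufficiently divisible. The following description shows that one can take any $n\in m\Z\setminus\{0\}$, and that $c(h)$ is a computable vertex. The element $g=h^m$ fixes a white vertex $w$. If $g\in\bk{t_w}$, or if $g$ fixes no edge at $w$, then $c(h)=w$. Otherwise $g$ fixes exactly one edge $[w,b]$ at $w$, which is found by solving conjugacy problems in $F_w$. Then $c(h)$ is the neighbour $w'$ of $b$ with $g\in\bk{t_{w'}}$ if there is one, and is $b$ if there is none.

\smallskip\noindent\emph{Degree at least two.} We use the following properties of $f$; see \cite[Section 4]{FH11} and \cite[Section 3]{FH19}.
\begin{itemize}
\item Every vertex is fixed. A non-fixed edge $E$, suitably oriented, satisfies $f(E)=E\cdot u$, where the \emph{suffix} $u$ is a non-trivial closed path in lower edges. The edge is \emph{linear} if $u$ is a Nielsen path.
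\item Periodic Nielsen paths have period one. They are concatenations of fixed edges and of closed paths $Ew^j\bar E$, where $E$ is linear and $w$ is the root of its suffix.
\item Each $f(E)$, and some iterate of each circuit, is completely split. This means that it is a concatenation, without cancellation under iteration, of edges, Nielsen paths and exceptional paths. The last two kinds cross only fixed and linear edges.
\end{itemize}

Call \emph{top} the edges whose iterates grow with the largest degree, which is at least $2$. A top edge occurs in no suffix, since it would be a term of the splitting and would make another edge grow faster. Collapsing the other edges in the universal cover of $Y$ therefore gives a minimal $G_0$-tree $S$, on which $F$ acts with trivial edge stabilisers. A circuit crossing a top edge has an iterate in which that edge is a term. Hence the top edges have degree $d$, and the elements of $F$ that are elliptic in $S$ are exactly those growing with degree less than $d$. So the family of non-trivial vertex stabilisers $F_v$ is invariant under $G$. Let $\calV$ be the set of their normalisers in $G$.

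The stabiliser in $G_0$ of an edge $E$ of $S$ is generated by the lift $t_E$ of $f$ that fixes the initial point of $E$. Suppose that $\bk{t_E}$ and $\bk{t_{E'}}$ are commensurable. Then the two initial points are joined by a periodic Nielsen path, so $t_E=t_{E'}$, and $E,E'$ have the same origin in $S$. Thus the edges in one commensurability class form a star. Its leaves $v$ have $F_v\neq1$, because suffixes are non-trivial. The commensurator of $\bk{t_E}$ in $G_0$ is $N_E\times\bk{t_E}$, where $N_E$ is the group of closed Nielsen paths at the initial point of $E$. It fixes the centre of the star. The stars, and the triviality of $N_E$, can be read from the fixed and linear edges of $Y$.

Whenever $N_E=1$ but the centre $v$ of the star has $F_v\neq1$, fold together the initial halves of the edges of the star. Let $T$ be the resulting tree. It has the following description in terms of $G$ and $\calV$ alone. Each member of $\calV$ is a vertex. For each commensurability class of infinite cyclic subgroups represented in at least two members of $\calV$, these members are joined by a star. If the commensurator of the class is not cyclic, the centre of the star is the member that contains it. Otherwise the centre is an additional vertex. Consequently $G$ acts on $T$. The action of $t$ is computed by conjugating the $F_v$ and the $t_E$, and (1) holds with infinite cyclic edge stabilisers.

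For (2), it suffices to show that $\theta$ carries $\calV$ to $\calV'$. Let $G$ act on $T'$ through $\theta$. The normal subgroup $F$ is finitely generated and not cyclic, so it acts minimally and cocompactly. Hence $\chi$ is non-zero on every edge stabiliser, and $F$ acts with trivial edge stabilisers. Thus, for $H'\in\calV'$, the group $H=\theta^{-1}(H')$ meets $F$ in a non-trivial free factor. By Macura's theorem $H$ has degree less than $d$. So $H\cap F$ lies in a unique $F_v$, and $H$ lies in a member of $\calV$. The same holds for $\theta^{-1}$, and no member of $\calV$ contains another. Therefore $\theta(\calV)=\calV'$.

For (3), if $\bk h$ is commensurable with an edge stabiliser, let $c(h)$ be the centre of the corresponding star. Otherwise let $c(h)$ be the only vertex fixed by $h$. By the description of the commensurators, the first case occurs exactly when $h^m$ is a power of some $t_E$. The exponent is determined by $\chi$, and there are finitely many conjugacy classes of $t_E$. So this is decided by the solution of the conjugacy problem in $G_0$ \cite{BMMV}.
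\end{proof}

\subsection{Unipotent fibrations}\label{sec:mono}

Let $G=F_n\rtimes_\alpha\Z$ be unipotent polynomial, with $n\geq2$. By \cite[Theorem 1.1]{CaL}, there are $t_1,\dots,t_{n-1}\in G$ with the following property. An epimorphism $\psi:G\to\Z$ has finitely generated kernel exactly when no $\psi(t_i)$ vanishes, and the kernel is then free of rank $1+\sum|\psi(t_i)|\geq n$. So a unipotent fibration has minimal rank, and any two have the same rank.

\begin{proof}[Proof of Theorem \ref{thm:mono}(1)]
For $x,y,z\in F(a,b)$, let
\[
G(x,y,z)=\bk{a,b,p,q,r,t\mid[t,a],\ [t,b],\ [p,xt],\ [q,yt],\ [r,zt]}.
\]
This is the mapping torus of the automorphism of $F(a,b,p,q,r)$ that fixes $a,b$ and conjugates $p,q,r$ by $x,y,z$ respectively. That automorphism grows at most linearly and is trivial on homology. Take $x=a$, $y=b^2$, $z=ab^2$, and let $\alpha,\beta$ be the monodromies of $G=G(x,y,z)$ and $G'=G(x,y^{-1},z^{-1})$. The substitution $b\mapsto bt^{-1}$ sends $xt$, $yt$, $zt$ to $xt$, $(y^{-1}t)^{-1}$, $(z^{-1}t)^{-1}$. So it defines an isomorphism $G\to G'$.

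The group $G$ is obtained from $F(a,b)\times\bk t$ by amalgamating the three groups
\[
\bk{a,p}\times\bk{xt},\qquad\bk{b,q}\times\bk{yt},\qquad\bk{z,r}\times\bk{zt}
\]
along $\bk{a,t}$, $\bk{b,t}$ and $\bk{z,t}$. The subgroups $\bk a,\bk b,\bk z$ of $F(a,b)$ are maximal cyclic and pairwise non-conjugate. So this tripod, with a black vertex in each edge, has the three properties listed in the degree one case above. It is therefore the canonical splitting. The same applies to $G'$.

If $[\alpha]$ is conjugate to $[\beta]^{\pm1}$, there is an isomorphism $\theta:G\to G'$ with $\chi'\theta=\pm\chi$. After a conjugation it preserves the central group $F(a,b)\times\bk t$. It also matches the centres of the three other white groups. So it sends $xt,yt,zt$, in some order, to conjugates of $(xt)^{\pm1},(y^{-1}t)^{\pm1},(z^{-1}t)^{\pm1}$, with one common sign. Kill $t$ and abelianise. We get an automorphism of $\Z^2$ sending
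\[
\{(1,0),(0,2),(1,2)\}\quad\text{to}\quad\pm\{(1,0),(0,-2),(-1,-2)\}.
\]
In each triple exactly one vector is the sum of the two others. It is primitive on the left and not on the right, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}(2)]
For $k\geq0$, define a unipotent automorphism of $F(a,b,c)$ by
\[
\alpha_k:\quad a\mapsto a,\quad b\mapsto ba,\quad c\mapsto cw_k,\qquad w_k=b^2a^k\,bab^{-1}\,a^{-k}b^{-2}a.
\]
The reduced word $\alpha_k^j(w_k)$ begins with $b$, ends with $a$, and has length $4j+2k+8$. So $\alpha_k$ grows quadratically. Its mapping torus is
\[
G_k=\bk{H,c\mid c^{-1}tc=w_kt},\qquad\text{where}\quad H=\bk{a,b,t\mid[a,t],\ b^{-1}tb=at}.
\]
Let $\eta$ be the automorphism of $H$ that fixes $a,t$ and sends $b$ to $bt$. Since $t$ commutes with $a$ and with $bab^{-1}$, we have
\[
\eta^k(w_0)=(bt^k)^3a(bt^k)^{-3}a=b\,(t^kbt^{-k})\,bab^{-1}\,(t^kbt^{-k})^{-1}\,b^{-1}a=w_k.
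\]
Hence all the groups $G_k$ are isomorphic.

The elements $w_kt$ are pairwise non-conjugate in $H$. To see this, view $H$ as an HNN extension of $\bk{a,t}$ with stable letter $b$. The word $w_kt$ is cyclically reduced, and its three consecutive letters $b$ are separated by the syllables $1$ and $a^k$. If it is conjugate to $w_lt$, Collins' lemma \cite[IV.2.5]{LS} gives integers $n_1,n_2,n_3$ with
\[
(at)^{-n_1}t^{n_2}=1,\qquad(at)^{-n_2}a^kt^{n_3}=a^l.
\]
Then $n_1=n_2=0$ and $k=l$.

Suppose that $[\alpha_k]$ is conjugate to $[\alpha_l]$, and let $\theta:G_k\to G_l$ be an isomorphism preserving $\chi$. The groups $F_v$ of the proof of Proposition \ref{prop:tree} form a system of proper free factors of $F_3$, and one of them contains $F(a,b)$. So $F(a,b)$ is, up to conjugacy, the only one of rank two. We may therefore assume that $\theta$ preserves $F(a,b)$ and $H$. Then $\theta(c)=uc^{\pm1}v$ with $u,v\in F(a,b)$. By Britton's lemma, $\theta(w_kt)$ is conjugate in $H$ to $t$ or to $w_lt$.

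The centraliser of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ in $\Out(F_2)=\GL_2(\Z)$ is generated by this matrix and $-I$. So $H$ has only two outer automorphisms that preserve $\chi$. For a given $l$ there are therefore at most four values of $k$, and the $[\alpha_k]$ fall into infinitely many conjugacy classes.
\end{proof}

\section{The mixed Whitehead problem in polynomial suspensions}

\subsection{Systems and their values}

In this section $G$ and $G'$ are polynomial suspensions.

\begin{defn}
A \emph{system} consists of finitely many equations \eqref{eq:eq} and finitely many \emph{ties}. A tie is a condition
\[
\gamma_i^{-1}\gamma_j\in A',
\]
where $A'=\bk{a'_1,\dots,a'_r}$ is a non-trivial abelian subgroup of $G'$. It is only allowed if the system contains equations $\theta_i(a_s)=a'_s$ and $\theta_j(a_s)=a'_s$, for some $a_1,\dots,a_r\in G$. The \emph{value} of a solution is
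\[
\bigl(\chi'\theta,\ (\chi'(\gamma_i))_i,\ (\gamma_i^{-1}\gamma_j)_{\rm ties}\bigr)\in\Hom(G,\Z)\times\Z^k\times\prod_{\rm ties}A'.
\]
\end{defn}

Since $A'$ is abelian, the equations for $\theta_j$ follow from the tie and the equations for $\theta_i$. We add them tacitly when we create a tie.

\begin{prop}\label{prop:poly}
Consider a system between polynomial suspensions. If $G\cong\Z^2$, assume that it contains an equation $\theta_i(a)=a'$ with $a\neq1$. Then its set of values is Presburger, and can be computed.
\end{prop}

We may assume that $G$ and $G'$ have the same degree $d$, and we argue by induction on $d$.

\subsection{Degree zero}

\begin{lem}
Proposition \ref{prop:poly} holds when $d=0$.
\end{lem}

\begin{proof}
Suppose first that $G$ and $G'$ are both $\Z$, both $\Z^2$ or both the Klein bottle group. Write the elements of $G'$ as $x^pt^q$, where $x$ generates the fibre. Multiplication is Presburger in these coordinates. Hence so are the equations and ties, as conditions on the frames and on the images of the generators of $G$. Bijectivity is also a Presburger condition. For $\Z$ and the Klein bottle group, the isomorphisms are given by $x\mapsto x^{\pm1}$, $t\mapsto x^pt^{\pm1}$. For $\Z^2$, the image of a primitive vector is prescribed, so the determinant is a linear function of the unknowns.

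Now let the fibres be non-abelian. The centres of $G,G'$ are infinite cyclic, with computable generators $z,z'$, and $m=\chi'(z')\neq0$. The groups $V=G/\bk z$ and $V'=G'/\bk{z'}$ are virtually free. We denote images in them by bars. If $\bar\chi':V'\to\Z/m$ is induced by $\chi'$, then $g\mapsto(\bar g,\chi'(g))$ identifies $G'$ with
\[
\{(v,n)\in V'\times\Z:\ \bar\chi'(v)\equiv n\bmod m\}.
\]
Thus an isomorphism $\theta$ is the same as an isomorphism $\bar\theta:V\to V'$ together with a homomorphism $\psi=\chi'\theta$, subject to $\psi(z)=\pm m$ and $\psi(g)\equiv\bar\chi'\bar\theta(\bar g)\bmod m$. An equality holds in $G'$ if and only if it holds in $V'$ and after applying $\chi'$. The second condition is linear in the value. It therefore suffices to compute the set of tuples
\begin{equation}\label{eq:reduced}
\bigl(\bar\chi'\bar\theta,\ (\bar\chi'(\bar\gamma_i))_i,\ (\bar\gamma_i^{-1}\bar\gamma_j)_{\rm ties}\bigr)
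\end{equation}
given by the solutions of the induced system between $V$ and $V'$.

A tie for which $\bar A'$ is finite is replaced by an equation, in finitely many ways. Ignore the other ties for a moment. By Theorem \ref{thm:DG} we find a solution of the equations, if there is one, and generators of the group $M$ that acts transitively on these solutions. For each remaining tie, the equations force $u=\bar\gamma_i^{-1}\bar\gamma_j$ to lie in the centraliser $C$ of $\bar A'$. As $\bar A'$ is infinite, $C$ is virtually cyclic and contains $\bar A'$ with finite index. An element $(\phi,(\delta_i))$ of $M$ acts on $C$ by
\[
u\longmapsto\delta_i^{-1}\phi(u)\delta_j=\phi_i(u)\cdot\delta_i^{-1}\delta_j,
\]
and $\phi_i$ fixes $\bar A'$ pointwise. So $M$ permutes the finitely many cosets of $\bar A'$ in $C$, and the stabiliser of $\bar A'$ acts on $\bar A'$ by translations.

Let $M_0\leq M$ be defined by three conditions: $\delta_i^{-1}\delta_j\in\bar A'$ for each remaining tie, $\phi$ acts trivially on $H_1(V';\Z/m)$, and each $\delta_i$ vanishes in $H_1(V';\Z/m)$. This subgroup has finite index and decidable membership. So we can compute generators for it, and representatives of its finitely many orbits on the solutions of the equations. An orbit satisfies the ties if and only if its representative does. Along such an orbit the first two entries of \eqref{eq:reduced} are constant. The third runs through a coset of the subgroup generated by the vectors $(\delta_i^{-1}\delta_j)_{\rm ties}$ of the generators of $M_0$.
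\end{proof}

\subsection{Anchoring the frames}

Now let $d\geq1$, and let $T,T'$ be the trees of Proposition \ref{prop:tree}. Say that a system is \emph{anchored} if one anchor is imposed on each frame, and if the two frames of each tie have the same anchor $(x,x')$, with $x$ fixed by the $a_s$ and $x'$ fixed by $A'$.

\begin{lem}\label{lem:anchor}
It suffices to compute the sets of values of anchored systems.
\end{lem}

\begin{proof}
By duplicating frames, with equations $\gamma_i^{-1}\gamma_j=1$, we arrange that each frame occurs in at most one tie. An equation \eqref{eq:eq} makes the anchors $\theta_j(x)=x'$ and $\theta_i(gx)=g'x'$ equivalent. So we need only anchor one frame $\gamma_i$ in each block.

Write the equations of the block as $\theta_i(h_l)=h'_l$, as in Section \ref{sec:frames}, and let $H=\bk{h_1,h_2,\dots}$. Each $h\in H$ has a prescribed image $h'$. If $H$ has no non-trivial elliptic element, it acts freely on $T$ and is free. So one of the following situations occurs, and we find one by enumeration.
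\begin{enumerate}[(a)]
\item $H$ contains an elliptic $h\neq1$. Then every solution has $\theta_i(c(h))=c(h')$.
\item $H$ contains two hyperbolic elements with disjoint axes. Then $\theta_i$ must send the bridge between these axes to the bridge between the axes of the prescribed images. This gives an anchor satisfied by every solution.
\item $H=\bk h$ with $h$ hyperbolic. If a frame $\gamma_j=\theta(g_j)^{-1}\gamma_ig'_j$ of the block occurs in a tie, the group $A'$ of this tie is a non-trivial subgroup of ${g'_j}^{-1}\bk{h'}g'_j$. Let $N\geq1$ be a common multiple of the indices of these subgroups, and let $Z=\bk{h'^N}$. Choose a vertex $x$ on the axis of $h$.
\item $H=1$. Then no frame of the block occurs in a tie. Let $Z=G'$, and choose any vertex $x$.
\end{enumerate}
In cases (c) and (d), replace $\gamma_i$ by $\gamma_iz$ with $z\in Z$, and change the other frames of the block accordingly. This takes solutions to solutions, and adds to the value the image of $z$ under an explicit homomorphism. It replaces $\theta_i(x)$ by $z^{-1}\theta_i(x)$. Now $Z$ acts cocompactly on the axis of $h'$ in case (c), and on $T'$ in case (d). So we may require $\theta_i(x)$ to be one of finitely many vertices, provided that we add the image of $Z$ to the set of values afterwards. Every frame now has an anchor.

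Consider a tie $u=\gamma_i^{-1}\gamma_j\in A'$, and let $a$ be one of its non-trivial elements $a_s$. Suppose that $a$ is elliptic. Then both blocks fall under (a) or (b), so their anchors are consequences of the equations. We replace the anchors of $\gamma_i$ and $\gamma_j$ by $(c(a),c(a'))$, which is also a consequence of the equations. By Proposition \ref{prop:tree}(3), these vertices are fixed by the $a_s$ and by $A'$.

Suppose that $a$ is hyperbolic. Then $A'$ acts freely on $T'$, since it would fix $c(y)$ if it contained an elliptic $y\neq1$. The anchors determine $\theta_i$ and $\theta_j$ on the axis of $a$, because these maps preserve the orientations of the axes and the projections to them. For $x$ on this axis, $u$ sends $\theta_j(x)$ to $\theta_i(x)$. So there is at most one possible $u$, and we replace the tie by an equation.
\end{proof}

\subsection{Passing to the vertex groups}

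\begin{proof}[Proof of Proposition \ref{prop:poly} for $d\geq1$]
By Lemma \ref{lem:anchor} we may assume that the system is anchored. Let $\X,\X'$ be the quotient graphs of groups. Every isomorphism has the form \eqref{eq:theta}. By Proposition \ref{prop:tree}(2), we can split into finitely many cases and assume that $\sigma$ and all the $\theta_e$ are given. We shall write a system for each pair $(\X_v,\X'_{\sigma v})$, with unknown isomorphism $\theta_v$.

The $\eps_e$ are frames of these systems, and \eqref{eq:bass}, applied to generators, gives equations. The $\lambda_i$ of \eqref{eq:anchor} are frames too. For the two frames of a tie we use the same paths $p,p'$. The tie then becomes the tie $\lambda_i^{-1}\lambda_j\in p'^{-1}A'p'$ in a vertex group.

An equation \eqref{eq:eq} becomes
\[
\lambda_i^{-1}\,\Theta(w)\,\lambda_j=w',\qquad\text{where } w=p_i^{-1}gp_j,\quad w'={p'_i}^{-1}g'p'_j.
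\]
Membership in the edge groups is decidable, since their fibres are finitely generated. So we can write these paths in reduced form, $w=g_0e_1\cdots e_ng_n$ and $w'=g'_0e'_1\cdots e'_{n'}g'_{n'}$. The image under $\Theta$ of a reduced path is reduced, so we need $n=n'$ and $e'_r=\sigma e_r$. For elements $u_r\in\X'_{e'_r}$, put
\[
\mu_r=\eps_{e_r}\tau_{e'_r}(u_r),\qquad\nu_r=\eps_{\bar e_r}\tau_{\bar e'_r}(u_r),\qquad\mu_0=\lambda_i,\qquad\nu_{n+1}=\lambda_j.
\]
Then $\Theta(e_r)=\nu_re'_r\mu_r^{-1}$. By the normal form theorem, the equation holds if and only if there are $u_1,\dots,u_n$ such that
\begin{equation}\label{eq:local}
\mu_r^{-1}\,\theta_{v_r}(g_r)\,\nu_{r+1}=g'_r\qquad(0\leq r\leq n),
\end{equation}
where $v_r$ is the vertex carrying $g_r$.

We take $\mu_r$ and $\nu_r$ as new frames and \eqref{eq:local} as new equations. Suppose that $\X'_{e'_r}$ is abelian. Then the conditions
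\[
\eps_{e_r}^{-1}\mu_r\in\tau_{e'_r}(\X'_{e'_r}),\qquad\eps_{\bar e_r}^{-1}\nu_r\in\tau_{\bar e'_r}(\X'_{e'_r})
\]
are ties, which are allowed because of \eqref{eq:bass}. That they involve the same $u_r$ is a linear relation between their values. If $\X'_{e'_r}$ is a Klein bottle group, we fix a representative $y$ of the coset of $u_r$ modulo the abelian subgroup of index two. We then argue in the same way with that subgroup, and with the frames $\mu_r\tau_{e'_r}(y)^{-1}$ and $\nu_r\tau_{\bar e'_r}(y)^{-1}$.

In each case, the solutions of the anchored system are thus obtained from a path $q$ and from solutions of the vertex systems whose values satisfy these linear relations. The vertex groups have degree less than $d$. Each has an incident edge with non-trivial group, so \eqref{eq:bass} supplies the equation required for $\Z^2$. By induction, their sets of values are computable Presburger sets. Remark \ref{rem:affine} finishes the proof.
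\end{proof}

\section{The mixed Whitehead problem in arbitrary suspensions}\label{sec:general}

\subsection{Relative hyperbolicity}

A subgroup of a torsion-free relatively hyperbolic group is \emph{elementary} if it is cyclic or parabolic. Each non-trivial element lies in a unique maximal elementary subgroup, and these subgroups are malnormal. Non-parabolic maximal cyclic subgroups can be added to the peripheral structure \cite{Osi}.

\begin{prop}\label{prop:relhyp}
Every suspension is hyperbolic relative to finitely many non-cyclic subgroups that are polynomial suspensions for the restriction of $\chi$. A non-cyclic polynomial suspension is parabolic in every torsion-free relatively hyperbolic group that contains it. Hence this peripheral structure is unique, and all isomorphisms preserve it.
\end{prop}

\begin{proof}
We may assume that $G$ is not free. By \cite[Theorem 1.1]{Lin}, it is hyperbolic relative to subgroups that are mapping tori of injective endomorphisms of finitely generated free groups. Discard the cyclic ones. Each remaining subgroup $H$ has Euler characteristic zero, so it is not free and $\chi(H)\neq0$. Its Euler characteristic is minus the rank of the finitely generated $\Q[t^{\pm1}]$-module $H_1(H\cap F;\Q)$. So this module has finite dimension, and $H$ is a suspension of finite rank. By \cite{GaL,Gho,DL}, $H$ is hyperbolic relative to the suspensions of the maximal polynomially growing subgroups of its fibre. The first assertion follows by transitivity \cite{DS}.

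For the second, we show by induction on the degree that a polynomial suspension $H$ is elementary. In degree zero it has non-trivial centre, and malnormality applies. In positive degree, the vertex groups of Proposition \ref{prop:tree} are elementary and adjacent ones meet non-trivially. So they all lie in one maximal elementary subgroup. This subgroup is normalised by $H$, and therefore contains $H$.
\end{proof}

\subsection{Rigid groups}

In this subsection, $W$ is a finitely generated torsion-free group with a given solution of the word problem. We are also given a finite family $\calE$ of non-trivial finitely generated subgroups, and a finite presentation of $W$ relative to $\calE$. We do not need presentations of the members of $\calE$.

Let $S$ be a finite generating set of $W$ containing generators of the members of $\calE$. Let $X$ be the cusped graph of \cite{GM}, obtained by attaching combinatorial horoballs to the Cayley graph. It is locally finite, its balls are computable, and $W$ acts freely on it. The \emph{depth} of a point is its distance to the Cayley graph. An element that moves a point by less than its depth preserves the horoball containing that point.

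\begin{lem}\label{lem:cusp}
There is a procedure that halts if and only if $W$ is hyperbolic relative to $\calE$. It then outputs a hyperbolicity constant $\delta\geq1$ for $X$, and a constant $K\geq100$ such that the following hold for all $D\geq1$.
\begin{enumerate}[(1)]
\item If $\bk{g,h}$ is not elementary, the points moved at most $D$ by both $g$ and $h$ have depth at most $D$, and form a set of diameter at most $KD$.
\item If $g\neq1$ is parabolic and moves $x$ at most $D$, then some vertex within $KD$ of $x$ is moved by $g$ less than its depth.
\end{enumerate}
\end{lem}

\begin{proof}
Relative hyperbolicity is equivalent to the hyperbolicity of $X$ \cite[Theorem 3.25]{GM}. Horoballs become simply connected when their short loops are filled. Hence so does $X$, when the loops up to a computable length are filled. By Gromov's local-to-global theorem (see \cite[Theorem A.1]{Cou}), $X$ is hyperbolic with an explicit constant as soon as, for some $\delta_0$ exceeding this length, all balls of radius $10^8\delta_0$ are $\delta_0$-hyperbolic. Horoballs are uniformly hyperbolic \cite[Theorem 3.8]{GM}, and the balls that are not deep in a horoball fall into finitely many orbits. So we can test the values of $\delta_0$ in turn.

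Below, $c$ denotes universal constants. Let $N$ be the number of elements that move a vertex of the Cayley graph at most $c\delta$.

For (1) we use Paulin's argument. The bound on the depth is clear. If $g,h$ move $x$ and $y$ at most $D$, they move each point of $[x,y]$ at most $D+c\delta$. So this geodesic has depth at most $D+c\delta$. By the shape of geodesics in horoballs \cite[Lemma 3.10]{GM}, it contains a vertex $z$ of the Cayley graph within $c(D+\delta)$ of its midpoint. Suppose that $d(x,y)$ exceeds a large universal multiple of $N(D+\delta)$. Then $g,h,h^2,\dots,h^N$ act near $z$ as translations along $[x,y]$, up to an error $c\delta$. So the commutators $[g,h^j]$, for $0\leq j\leq N$, move $z$ at most $c\delta$, and two of them coincide. Thus $g$ commutes with a non-trivial power of $h$, and $\bk{g,h}$ is elementary.

For (2), suppose first that $x$ is outside the horoball preserved by $g$. Let $y$ be the first point of this horoball on a ray from $x$ to its point at infinity. The elements $1,g,\dots,g^N$ are parabolic and move $x$ at most $ND$. If $d(x,y)>ND+c\delta$, they all move $y$ at most $c\delta$, contrary to the definition of $N$. So in all cases the horoball comes within $ND+c\delta$ of $x$. The points of the ray are moved at most $D+c\delta$, and it suffices to follow it to a greater depth than that.
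\end{proof}

By (2), we can decide whether a tuple is conjugate into a given member of $\calE$. We can therefore decide whether it generates an elementary group, that is, a parabolic or abelian one. A non-elementary tuple contains a non-elementary pair. So (1) bounds the length of any element conjugating it to another given tuple, and we can decide whether there is such an element.

Assume now that $W$ is hyperbolic relative to $\calE$ and not elementary. Let $Q_1,\dots,Q_l$ be tuples in $W$. We say that $W$ is \emph{rigid} if it fixes a point in every $\R$-tree on which it acts with elementary arc stabilisers, and with the members of $\calE$ and the groups $\bk{Q_i}$ elliptic. By \cite[Theorem 9.9]{GL15}, this is equivalent to the absence of a splitting over an elementary subgroup relative to these groups.

\begin{prop}\label{prop:rigid}
There is a procedure that halts if and only if $W$ is rigid. Suppose that it is, and let $(W',\calE',(Q'_i))$ be a second such triple. Consider the isomorphisms $W\to W'$ that preserve the peripheral structures and send each $Q_i$ to a conjugate of $Q'_i$. One can compute a finite set of maps $S\to W'$ that contains, up to conjugation, the restrictions of all of them.
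\end{prop}

\begin{proof}
Let $\Omega$ be the set of formal expressions built from symbols $go$, for $g\in W$, by repeated use of a binary symbol $m(\cdot,\cdot)$. The group $W$ acts freely on $\Omega$. For an integer $K\geq100$, consider the following conditions on a function $d:\Omega\times\Omega\to\R$.
\begin{enumerate}[(i)]
\item $d$ is an invariant pseudometric satisfying the four-point condition of trees, and $m(x,y)$ is at distance $d(x,y)/2$ from $x$ and from $y$.
\item $\max_{s\in S}d(o,so)=1\leq\max_{s\in S}d(x,sx)$ for all $x$.
\item $d(o,g^2o)\leq d(o,go)$ when $g$ lies in a member of $\calE$ or in some $\bk{Q_i}$.
\item $d(x,y)\leq K\max\{d(x,gx),d(x,hx),d(y,gy),d(y,hy)\}$ when $\bk{g,h}$ is not elementary.
\end{enumerate}
This is a recursively enumerable list of conditions. Each is a finite disjunction of finite systems of non-strict linear inequalities in the values of $d$.

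We claim that the list has a solution if and only if $W$ is not rigid. Given a solution, the completion of the associated metric space is an $\R$-tree by (i). It has no fixed point by (ii), and its arc stabilisers are elementary by (iv). The required subgroups are elliptic by (iii) and Serre's lemma.

Conversely, take such a tree without a fixed point. Send $o$ to a point that minimises the displacement of $S$, send $m$ to the midpoint map, and rescale. Only (iv) needs checking. If it fails, $g$ and $h$ translate along the middle of $[x,y]$ by small amounts. So $[g,h]$ and its conjugates by $g$ and by $h$ fix a common arc. By malnormality, $\bk{g,h}$ is then elementary. This proves the claim.

Conditions (i) and (ii) bound each value of $d$. By compactness of a product of intervals, $W$ is therefore rigid if and only if some finite part of the list has no solution. Linear programming detects this, which gives the procedure.

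Now let $W$ be rigid, and take for $K$ the constant of $W'$. Find a finite part $\mathcal L$ of the list with no solution. Then find a rational $\epsilon>0$ such that $\mathcal L$ still has no solution when each inequality is relaxed by $\epsilon$; it exists by Farkas' lemma.

Let $\theta$ be one of the isomorphisms considered. Let $o'\in X'$ minimise the displacement of $\theta(S)$, and let $\lambda$ be this minimum, which is attained by Lemma \ref{lem:cusp}(1). Map $\Omega$ equivariantly to $X'$, sending $o$ to $o'$ and each $m(x,y)$ to a midpoint. Pull back the metric and divide it by $\lambda$. Condition (ii) holds exactly, (i) holds up to $c\delta'/\lambda$, and (iv) holds up to $K/\lambda$ by Lemma \ref{lem:cusp}(1). In (iii), the element $\theta(g)$ is parabolic or is conjugate to a known word $g'$ in $Q'_i$. Its stable translation length is at most $|g'|$, or is zero in the parabolic case. So (iii) holds up to $(|g'|+c\delta')/\lambda$.

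Thus $\mathcal L$ holds up to $C/\lambda$, where $C$ is computable and independent of $\theta$. It follows that $\lambda\leq C/\epsilon$. The point $o'$ has depth at most $\max(\lambda,1)$, so a conjugate of $\theta(S)$ lies in a computable ball of $X'$.
\end{proof}

\subsection{Surface groups}

In infinite rank, JSJ splittings can have surface vertices, and we must follow $\chi$ through their mapping class groups.

\begin{lem}\label{lem:surface}
Let $W,W'$ be the fundamental groups of compact hyperbolic surfaces, with boundary elements $c_1,\dots,c_k$ and $c'_1,\dots,c'_k$, where $k\geq0$. Let $\chi,\chi'$ be homomorphisms from them to $\Z$. Consider the solutions of the equations $\theta_j(c_j)=c'_j$ that satisfy $\chi'\theta=\chi$. Their vectors $(\chi'(\gamma_j))_j$ form a computable Presburger set.
\end{lem}

\begin{proof}
The case $\chi=0$ follows from Theorem \ref{thm:DG}, so let $\chi\neq0$. By that theorem we find a solution $(\theta,(\gamma_j))$ of the equations alone, if there is one. We also find generators of the group $M$ of all $(\phi,(\delta_j))$ with $\phi\in\Aut(W)$ and $\phi_j(c_j)=c_j$. This group acts linearly on the right on $L=\Hom(W,\Z)\times\Z^k$, by
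\[
(\psi,(s_j))\longmapsto(\psi\phi,(s_j+\psi(\delta_j))).
\]
We want the set of $s$ such that $(\chi,s)$ is in the orbit of $\xi=(\chi'\theta,(\chi'(\gamma_j)))$.

The stabiliser of $\chi$ acts on $\{\chi\}\times\Z^k$ by translations, and these include a non-zero multiple of each basis vector. Indeed, if $\chi(c_j)\neq0$, take $\phi=\mathrm{id}$ and $\delta_j=c_j$. If $\chi(c_j)=0$, slide the $j$-th boundary component around an orientation-preserving loop on which $\chi$ is non-zero. This homeomorphism becomes isotopic to the identity when that component is capped off, so it preserves $\chi$ and changes only $s_j$. We can thus compute $n\geq1$ such that the desired set is invariant under $n\Z^k$.

Let $M_0$ be the kernel of the action of $M$ on $L/nL$. For each coset representative $\mu$ of $M_0$, we have only to decide whether $\chi$ is in the $M_0$-orbit of the first component of $\xi\mu$. Let $\Lambda\leq\Hom(W,\Z)$ be the subgroup of classes that vanish on the boundary. It is the first cohomology of the capped-off surface, and $M$ preserves $\chi+\Lambda$.

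Suppose that $b=\chi(c_j)\neq0$ for some $j$. Sliding that boundary component along a two-sided simple loop acts on $\chi+\Lambda$ as the translation by $\pm b$ times the class dual to the loop. These classes generate $\Lambda$. So $M_0$ realises all translations by $Nb\Lambda$, where $N=[M:M_0]$. Its orbits are then read in the finite set $(\chi+\Lambda)/Nb\Lambda$.

Otherwise $\chi\in\Lambda$. If the surface is orientable, the image of $M_0$ in $\GL(\Lambda)$ has finite index in the group preserving the intersection form up to sign. If not, it has finite index in $\GL(\Lambda)$ \cite{GP}. Coset enumeration gives its index and decides membership in it. It is thus an explicitly given arithmetic group, and the orbit problem on $\Lambda$ is solved by Grunewald and Segal \cite[Algorithm A]{GS}.
\end{proof}

\subsection{The canonical splitting relative to the tuples}

Let $G$ be a suspension, with the peripheral structure of Proposition \ref{prop:relhyp} and with non-trivial tuples $P_1,\dots,P_k$. In this subsection $G$ is not elementary, and is freely indecomposable relative to the groups $\bk{P_i}$. A $G$-tree is \emph{admissible} if its edge stabilisers are elementary, and the parabolic subgroups and the $\bk{P_i}$ are elliptic.

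A vertex $w$ with non-elementary stabiliser $G_w$ is \emph{rigid} if $G_w$ is hyperbolic relative to its incident edge groups, and is rigid for these groups and for the non-elementary tuples $P_i$ conjugate into it. It is a \emph{surface vertex} if there is no such tuple, and $G_w$ is the fundamental group of a compact surface whose boundary subgroups are the incident edge groups.

\begin{defn}
An admissible bipartite tree, with finite quotient and with non-trivial finitely generated edge stabilisers, is \emph{adapted} if the following hold.
\begin{enumerate}[(a)]
\item The white stabilisers are not elementary. The black stabilisers are pairwise distinct maximal elementary subgroups. They include all those that are parabolic or contain a conjugate of some $P_i$. The other black vertices, called \emph{plain}, have valence at least $2$.
\item Every white vertex is rigid or is a surface vertex.
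\item No plain vertex of valence $2$ lies between two surface vertices.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:JSJ}
There is a unique adapted tree, and it can be computed.
\end{prop}

\begin{proof}
\emph{Existence.} Take the canonical JSJ tree of Guirardel and Levitt over elementary subgroups, relative to the parabolic subgroups and the $\bk{P_i}$; see \cite[Section 3]{GL15} and \cite[Section 9.3]{GL17}. It is its own tree of cylinders. Its edge stabilisers are finitely generated and are elliptic in every admissible tree. Each non-elementary vertex group is quadratically hanging or is elliptic in every admissible tree. Each is hyperbolic relative to its incident edge groups and the maximal parabolic subgroups it contains.

A maximal elementary subgroup that is required by (a), and is not yet a black stabiliser, fixes a unique white vertex. Attach a black leaf there for it, and call the resulting tree $J$. By relative free indecomposability, every boundary subgroup of a quadratically hanging vertex is now an edge group. The other white vertices are rigid, since a relative splitting of one of them would refine $J$. Suppose that (c) fails. The plain vertex then comes from an essential simple geodesic, possibly one-sided, in a larger surface. Another simple geodesic crosses it \cite[Section 5.1]{GL17}, and is dual to an admissible tree in which an edge group of $J$ is not elliptic. So (c) holds, and $J$ is adapted.

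\smallskip\noindent\emph{Uniqueness.} Let $T$ be adapted. Recall that a minimal action of a surface group on a tree, with cyclic edge stabilisers and elliptic boundary subgroups, is dual to a family of disjoint simple geodesics \cite[Section 5.1]{GL17}. Cut each surface of $J$ along the geodesics dual to its action on $T$, and insert a plain vertex of valence $2$ for each lift of a geodesic. The resulting tree $\hat J$ satisfies (a), and its vertex groups are elliptic in $T$. So there is an equivariant map $\hat J\to T$.

Each white vertex of $T$ is the only fixed point of its stabiliser, so it lies in the image of this map. Hence so does each edge at a plain vertex $b$. Thus $G_b$ contains an edge group of $\hat J$, and is a black stabiliser of $\hat J$. All edge groups of $T$ are therefore elliptic in $\hat J$, and so are its rigid vertex groups. Cut the surfaces of $T$ along the geodesics dual to their actions on $\hat J$, to obtain a tree $\hat T$.

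The white groups of each of $\hat J,\hat T$ are elliptic in the other. A non-elementary group fixes at most one vertex, so the two trees have the same white groups. These groups determine a tree satisfying (a). Indeed, the plain groups are the remaining maximal elementary subgroups that meet two white groups non-trivially, and a white and a black vertex are adjacent exactly when their groups meet non-trivially. So $\hat T=\hat J$. By (c), both $T$ and $J$ are obtained from this tree by collapsing the stars of the plain vertices of valence $2$ that lie between surface vertices. Hence $T=J$.

\smallskip\noindent\emph{Computation.} By Tietze transformations, enumerate the presentations of $G$ that have the shape of a bipartite graph of groups, with the following data. Each black vertex carries a presentation of $\Z$, or of a polynomial suspension whose fibre is the kernel of $\chi$; growth is checked by \cite{FH18}. Each white vertex $w$ carries a finitely presented group $\tilde G_w$. Each edge $e$ carries two tuples of words to be identified, $a_e$ at its white end and $b_e$ at its black end. A conjugate of each $P_i$ is written in some vertex group. Since $G$ is coherent, $J$ arises from such a presentation.

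The groups $\tilde G_w$ need not embed in $G$. However, replace the black groups and the edge groups by their images in $G$, and divide each $\tilde G_w$ by the relations that hold in the incident edge groups. This gives a graph of groups with injective edge maps, whose fundamental group is still $G$. So this quotient of $\tilde G_w$ is its image $G_w\leq G$. We thus know a finite presentation of $G_w$ relative to its edge groups, and a solution of its word problem.

For all candidates in parallel, we seek a proof that the tree is adapted. The procedure of \cite{DG13} takes a finite presentation, a solution of the word problem and generators of some subgroups. It halts exactly when the group is hyperbolic relative to these subgroups, and then gives presentations of them. Applied to the black groups, it lets us certify that they embed and form a peripheral structure. By Proposition \ref{prop:relhyp}, they are then distinct maximal elementary subgroups and include the parabolic ones.

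Lemma \ref{lem:cusp} certifies that each $G_w$ is hyperbolic relative to its edge groups. It also lets us check that $G_w$, and the tuples written in it, are not elementary. The edge groups are subgroups of known black groups, so we can tell which are trivial or cyclic, and compute the valences of the plain vertices. We can also decide whether $w$ is a surface vertex. For this its edge groups must be cyclic, and then $G_w$ is hyperbolic with a known presentation. Theorem \ref{thm:DG} compares it with the finitely many surfaces that have the same first Betti number. So (c) can be checked. Finally, Proposition \ref{prop:rigid} certifies that the other white vertices are rigid. All these tests succeed for $J$, so the search terminates.
\end{proof}

\subsection{Solving the mixed Whitehead problem}

\begin{proof}[Proof of Theorem \ref{thm:MWP}]
A trivial tuple puts no condition on its frame, so we assume that all tuples are non-trivial.

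\smallskip\noindent\emph{Step 1: free products.} Touikan's algorithm \cite[Theorem A]{Tou} applies to a finitely presented group without $2$-torsion and with solvable word problem. It decides whether the group splits freely relative to finitely many given elements. Apply it to the entries of each tuple and to their pairwise products. By Serre's lemma, and by searching for a splitting whenever one exists, we obtain the relative Grushko decompositions
\[
G=G_1*\dots*G_p*L,\qquad G'=G'_1*\dots*G'_{p'}*L'.
\]
Here $L,L'$ are free and, after conjugation, each tuple lies in one of the other factors. A solution must match the $G_j$ with the $G'_j$ up to conjugacy, and $L,L'$ must have the same rank. Conversely, solutions for matched factors can be combined. This reduces (1) to the factors.

For (2), let $m\Z=\sum_j\chi(G_j)$. A solution induces an isomorphism $L\to L'$ that matches the maps to $\Z/m\Z$ given by $\chi$ and $\chi'$. The existence of such an isomorphism is a question of linear algebra. If there is one, it can be combined with any solutions for the factors: multiply the images of a basis of $L$ by elements of $G'_1*\dots*G'_p$ so as to get $\chi'\theta=\chi$. The frames of the tuples in $G_j$ are those of the solution for $G_j$, multiplied on the left by a common element $q_j\in G'$. Partial conjugations show that the integers $\chi'(q_j)$ take all values in $\chi'(G')$, independently of one another. So (2) also reduces to the factors.

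We now assume that $G,G'$ are freely indecomposable relative to the tuples. For each of them, we search in parallel for an adapted splitting, and for a presentation as a cyclic group or a polynomial suspension. In the second event Proposition \ref{prop:poly} applies, except to cyclic groups and to $\Z^2$ without tuples, where the problem is immediate. So let $\X,\X'$ be adapted splittings.

\smallskip\noindent\emph{Step 2: the problems at the vertices.} By uniqueness, every solution has the form \eqref{eq:theta}. Fix $\sigma$, preserving the colours and the surface vertices. A non-elementary tuple fixes a unique vertex, and an elementary one fixes a unique black vertex. This gives an anchor for each $\gamma_i$. By \eqref{eq:anchor}, the condition on $P_i$ becomes $\theta_v(P_i)=\lambda_iP'_i\lambda_i^{-1}$ in a vertex group.

Let $w$ be a white vertex that is not a surface vertex, and let $w'=\sigma w$. Apply Proposition \ref{prop:rigid} from $G_w$ to $G'_{w'}$, and also in the opposite direction. Regard the resulting maps as substitutions of words. Keep those maps $f$ of the first list that pass the following decidable tests.
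\begin{itemize}
\item $f$ defines a homomorphism $\tilde G_w\to G'_{w'}$.
\item For some $f'$ in the opposite list, $ff'$ agrees on the generators with an inner automorphism of $G'_{w'}$. In particular $f$ is onto.
\item $f$ sends each $P_i$ at $w$ to a conjugate of $P'_i$. This determines $\lambda_i$, since $P'_i$ has trivial centraliser.
\item For each edge $e$ with $\tau(e)=w$, the tuple $f(a_e)$ is non-trivial and is conjugate into the group of $\sigma e$.
\end{itemize}
For any solution, $\theta_w$ is one of the maps kept, up to an inner automorphism that we may remove. Choose one of them. For each $e$, choose $\eps_e$ that conjugates $f(a_e)$ into the edge group. By malnormality this choice is unique up to the edge group, so by Section \ref{sec:gog} it loses no solution. It determines the tuple $b'_e$, in the adjacent black group of $\X'$, to which $b_e$ must be sent up to the frame $\eps_{\bar e}$.

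For an edge at a surface vertex, we choose one of the two possible isomorphisms $\theta_e$. This also determines $b'_e$.

After these finitely many choices, each surface vertex and each black vertex carries a set of equations, with frames among the $\eps_e$ and $\lambda_i$. For (1), we decide whether they all have solutions, by Theorem \ref{thm:DG} and Proposition \ref{prop:poly}. For (2), we impose $\chi'\theta_v=\chi$ at every vertex. By Lemma \ref{lem:surface} and Proposition \ref{prop:poly}, the possible integers $\chi'(\eps_e)$ and $\chi'(\lambda_i)$ then form a computable Presburger set; for cyclic black groups this is clear. By Remark \ref{rem:affine}, we can impose $\chi'\theta=\chi$ on this set and compute the vectors $(\chi'(\gamma_i))_i$.

\smallskip\noindent\emph{Step 3: injectivity.} Step 2 accounts for every solution, but we have not shown that the maps $f$ come from isomorphisms. Nevertheless, any data accepted in Step 2 respect all the relations of our presentation of $G$. So they define a homomorphism $\theta:G\to G'$ with $\theta(P_i)=\gamma_iP'_i\gamma_i^{-1}$. It is onto, because $\sigma$ is a graph isomorphism and the vertex maps are onto.

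Run Step 2 for problem (1) from $G'$ to $G$. If nothing is accepted, the original problem has no solution. Otherwise there is an epimorphism $G'\to G$. As $G$ is Hopfian, every epimorphism $G\to G'$ is then an isomorphism, and the answer of Step 2 is correct.
\end{proof}

\section{Effective Minkowskian congruences}\label{sec:Mink}

\subsection{Preliminaries on free groups}

We use two classical facts, valid in any rank. An automorphism of a free group that preserves every conjugacy class is inner \cite{Gro}. For each prime $\ell$, non-conjugate elements remain non-conjugate in some finite $\ell$-group quotient \cite[I.4.8]{LS}.

Let $F$ be a non-abelian free group, and let $\bigoplus_cL_c$ be the free Lie ring given by its lower central series. Let $O_c\leq\Out(F)$ consist of the classes that are inner on the largest nilpotent quotient of class $c$. By the two facts, $\bigcap_cO_c=1$. The group $O_c/O_{c+1}$ embeds in the quotient of $\Hom(L_1,L_{c+1})$ by the maps $[x,\cdot\,]$ with $x\in L_c$. This quotient is torsion-free, because the free Lie ring has trivial centre modulo each prime. Hence $O_1$ is torsion-free, a result of Baumslag and Taylor \cite{BT}. With Minkowski's theorem, it follows that finite subgroups of $\Out(F_n)$ embed in $\GL_n(\Z)$ and in $\GL_n(\Z/3)$.

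\begin{lem}\label{lem:roots}
Let $a\in\Out(F_n)$ have infinite order.
\begin{enumerate}[(1)]
\item One can compute a bound on the primes $p$ for which $a$ is a $p$-th power.
\item Given $r\geq1$, one can compute a characteristic subgroup $K$ of finite index in $F_n$ such that $r$ divides the order of $a$ in $\Out(F_n/K)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $a=\rho^p$ and $e=|\GL_n(\Z/3)|$. Let $A$ and $R$ be the matrices of $a^e$ and $\rho^e$. Then $A=R^p$ and $R\equiv I\bmod3$.

Suppose that $A$ has spectral radius $\lambda>1$. The characteristic polynomial of $R$ is one of the finitely many monic integer polynomials of degree $n$ whose roots have modulus at most $\lambda$. It has a root of modulus $\lambda^{1/p}$, and this bounds $p$.

Otherwise the eigenvalues of $R$ are roots of unity congruent to $1$ modulo $3$, so $R$ is unipotent. If $p\geq n$, the binomial formula gives $A\equiv I\bmod p$. This bounds $p$ unless $A=I$. In that last case $R=I$. Let $c$ be maximal with $a^e\in O_c$. The successive quotients of the filtration are torsion-free, so $\rho^e\in O_c$. Hence $p$ divides the image of $a^e$, which is a computable non-zero element of a finitely generated free abelian group.

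(2) It suffices to prove that $K$ exists, since it can then be found by search. By taking intersections, we may assume that $r$ is a power of a prime $\ell$. Some power $b\neq1$ of $a$ acts trivially on $H_1(F_n;\Z/\ell)$. Then $b$ has $\ell$-power order on every characteristic finite $\ell$-group quotient. By the two facts above, $b^r$ is not inner on one of these quotients. There, the order of $b$ is divisible by $r$, and so is that of $a$.
\end{proof}

\subsection{Minkowskian congruences}

\begin{proof}[Proof of Theorem \ref{thm:Mink}]
We may assume that $\chi$ is onto. Indeed, if $\chi=0$ and $G\neq1$, then $G$ is free and any epimorphism to $\Z$ will do. Choose $t$ with $\chi(t)=1$. If $F$ has rank at most $1$, then $G$ is $\Z$, $\Z^2$ or the Klein bottle group, and $Q=H_1(G;\Z/6)$ works. Assume from now on that $F$ is non-abelian.

In each of the two cases below we compute a subgroup $K$ of finite index in $F$, normal in $G$. Some power $t^m$ is central in $G/K$. Then $K\bk{t^m}$ has finite index in $G$ and meets $F$ in $K$. Let $N$ be a characteristic subgroup of finite index in $G$, contained in $K\bk{t^m}$ and in $G^3[G,G]$. Put $Q=G/N$.

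Suppose that the kernel of $\Out(G)\to\Out(Q)$ contains an element of prime order $p$. Represent it by an automorphism $\phi$ that induces the identity on $Q$. It acts on $\Hom(G,\Z)$ with finite order, and trivially modulo $3$, hence trivially. So $\phi$ preserves $\chi$ and $F$, and it induces the identity on $F/K$. The automorphism $\phi^p$ is the conjugation by some $h\in G$; put $k=\chi(h)$.

An automorphism that preserves $\chi$ and is the identity on $F$ is the identity, since $F$ has trivial centre. To reach a contradiction, it is therefore enough to show that $\phi$ agrees on $F$ with an inner automorphism of $G$.

\smallskip\noindent\emph{Case 1: $F$ has infinite rank.} The abelianisation $B$ of $F$ is a $\Z[t^{\pm1}]$-module with a computable finite presentation. Let $r$ be the dimension of $B\otimes\Q(t)$. We are in this case exactly when $r>0$, so the two cases can be told apart.

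For $\ell=2,3$, the module $B/\ell B$ is infinite and finitely generated over the principal ideal domain $\mathbb F_\ell[t^{\pm1}]$. So it is the sum of a non-zero free module and a finite torsion module. Choose a positive multiple $m$ of $r$ such that $t^m$ acts trivially on both torsion modules. Let $K$ be the kernel of
\[
F\longrightarrow B/(6,\,t^m-1)B.
\]

The map $\phi$ induces a module automorphism $u$ of $B$, with $u^p=t^k$, which is trivial on this quotient. Because of the free summands, $t$ has order exactly $m$ on the quotient. So $m$ divides $k$, and hence $r$ divides $k$. On the other hand $\det(u)^p=t^{kr}$ in $\Q(t)$, so $p$ divides $kr$. Therefore $p$ divides $k$. Put $v=t^{-k/p}u$, so that $v^p=1$, and let $s=1+v+\dots+v^{p-1}$.

Choose $\ell\in\{2,3\}$ different from $p$. Then $B/\ell B=B_1\oplus B_2$, where $B_1=\ker(v-1)$ and $B_2=\ker s$. On each quotient $B_i/(t^m-1)B_i$, the map $v$ acts as $t^{-k/p}$. In particular $v$ is trivial on $B_2/(t-1)B_2$. This quotient is then killed by $s=p$, so it is zero, and $B_2$ is a torsion module. Hence $B_1$ has a non-zero free summand, which forces $m$ to divide $k/p$. By the choice of $m$ we have $(t^m-1)B_2=0$. So $v$ is trivial on $B_2$, and $B_2=0$.

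Thus $v$ is trivial modulo $\ell$. If $v\neq1$, the kernel of $s$ in the free abelian group $B$ is non-zero, and contains a primitive vector $x$. But then $0=sx\equiv px\bmod\ell B$, which is impossible. So $v=1$.

Compose $\phi$ with the conjugation by $t^{-k/p}$. The result acts trivially on $B$, and its $p$-th power is the conjugation by an element of $F$. Since $O_1$ is torsion-free, it is inner on $F$. This is the desired contradiction.

\smallskip\noindent\emph{Case 2: $F$ has finite rank $n$.} Tietze transformations give a basis of $F$ and the monodromy. Let $a$ and $x$ be the classes in $\Out(F)$ of the monodromy and of $\phi|_F$. They commute, $x^p=a^k$, and $x\notin\bk a$. If $a$ has finite order, take $K=F^3[F,F]$. Then $x$ has finite order and is trivial modulo $3$, so $x=1$, a contradiction.

Suppose that $a$ has infinite order, and let $e=|\GL_n(\Z/3)|$. Let $b\geq n+1$ be a bound given by Lemma \ref{lem:roots}(1). By Lemma \ref{lem:roots}(2), choose a characteristic subgroup $K\leq F^3[F,F]$ such that $e\cdot b!$ divides the order of $a$ in $\Out(F/K)$. Since $x$ is trivial in $\Out(F/K)$, it follows that $e\cdot b!$ divides $k$.

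If $p$ does not divide $k$, write $ik+jp=1$. Then $a=(x^ia^j)^p$, so $p\leq b$, and $p$ divides $k$ after all. Thus $p$ divides $k$, and $y=xa^{-k/p}$ has order $p$ in $\Out(F)$. Its image in $\GL_n(\Z)$ has order $p$ too, so $p\leq n+1\leq b$. Hence $e$ divides $k/p$. Both $x$ and $a^{k/p}$ are then trivial modulo $3$, and so is $y$. This is impossible for a non-trivial element of finite order.
\end{proof}

\end{document}
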